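\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\Rect}{\mathsf{Rect}}
\newcommand{\op}{\overline{\phi}}
\newcommand{\up}{\underline{\phi}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Med}{Med}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
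\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The scaling limit of Liouville last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Liouville last passage percolation is the directed analogue of the Liouville quantum gravity (LQG) metric. Each vertex of a fine planar lattice carries the weight $e^{\xi h}$, where $h$ is a mollified Gaussian free field, and one maximizes the total weight along up-right paths. Its weak coupling version, with weights linear in the field, was introduced by Ganguly, Ginsburg and Nam, who found logarithmic corrections to linear growth.

We construct the scaling limit of the exponential model in its entire subcritical phase, which we show contains every $\xi\in(0,1)$. The rescaled passage times converge in probability, locally uniformly in the endpoints, to a continuous random directed metric. The limit does not depend on the mollifier, or on whether paths live on the lattice or in the continuum, and it obeys the locality, Weyl scaling and scale covariance rules of LQG. Up to constant factors the normalization is a pure power of the mesh. Geodesics converge as well. Their limits are Lipschitz curves whose tangent is almost everywhere horizontal or vertical.

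The main tool is a multi-scale inequality that bounds the weight of an arbitrary directed path in terms of chains of squares that can all be crossed diagonally.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A log-correlated field has the same statistics at every scale, so an optimal path in such an environment has something to gain at every scale. When the path is unconstrained and minimizes the integral of the exponential of the Gaussian free field (GFF), these gains produce the Liouville quantum gravity (LQG) metric, whose construction was completed in \cite{DDDF20,GM21}. This paper constructs the corresponding object for last passage percolation (LPP), where paths are directed and the weight is maximized.

For $u,v\in\R^2$ we write $u\preceq v$ if both coordinates of $v-u$ are non-negative, and $u\prec v$ if both are positive. A \emph{directed path} is a continuous curve $\pi=(\pi_1,\pi_2)$ with non-decreasing coordinates. We always parametrize it so that $\pi_1(s)+\pi_2(s)=s$.

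\begin{definition}[Liouville last passage percolation]\label{def:llpp}
Let $h$ be a whole-plane GFF, with covariance $-\log|z-z'|$ on test functions of mean zero, and with average zero on the unit circle. Fix a \emph{mollifier} $\chi$, that is, a smooth probability density with compact support in the open unit disc. For $\e\in(0,1]$ put $\chi_\e=\e^{-2}\chi(\cdot/\e)$ and $h_\e=h*\chi_\e$. Given $\xi>0$, the \emph{weight} of a directed path $\pi$ is defined by one of the following three \emph{rules}:
\[
 \text{(L)}\ \ \e\sum_{z\in\pi\cap\e\Z^2}e^{\xi h_\e(z)},\qquad
 \text{(A)}\ \ \int e^{\xi h_\e(\pi(s))}\,ds,\qquad
 \text{(P)}\ \ \int e^{\xi h_\e(\pi(s))}\sqrt{\pi_1'(s)\pi_2'(s)}\,ds .
\]
In (L) we take $\e=2^{-n}$ with $n$ an integer, and we omit the last point of $\pi$ from the sum. For $u\preceq v$, the \emph{last passage time} $L_\e(u,v)$ is the largest weight of a directed path from $u$ to $v$. A path attaining it is a \emph{maximizer}.
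\end{definition}

Rule (L) is ordinary lattice LPP with vertex weights $\e e^{\xi h_\e}$, and (A) is its continuum version. Rule (P) is the proper time in the Lorentzian metric $e^{2\xi h_\e}\,dx\,dy$. In each case the weight is additive under concatenation. Maximizers exist: under (L) there are finitely many possible weights, and under (A) and (P) the weight is upper semicontinuous on the compact set of paths.

\subsection*{Directed paths in log-correlated environments}
Ganguly, Ginsburg and Nam \cite{GGN24} began the study of LPP in hierarchical environments. One of their two examples takes the weights to be the values of a branching random walk, a model they present as the weak coupling version of a directed form of LQG. They showed that its passage time across a box of side $n$ is at least of order $n(\log n)^{1/2}/\log\log n$. For their other example, independent weights with an inverse square tail, the order $n(\log n)^{3/4}$ of the mean has since been established by Baslingker, Spivak and Vir\'ag \cite{BSV26}. Directed paths in fractal percolation are studied in \cite{GGJ26}, and related critical variational problems in white noise are studied in \cite{OPW25,COP26}.

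When the weights are linear in the field, the contributions of different scales add up. Exponentiating the field makes them multiply, and one can then hope for a limit that is random at leading order. We know of no earlier convergence or tightness result for the model of Definition \ref{def:llpp}. A different directed LQG metric has been conjectured to describe oriented random planar maps \cite{BG25,BGW26}. There the admissible directions come from the orientation of the map rather than from the Euclidean order.

\subsubsection*{The subcritical phase}
Under rule (L), let
\begin{equation}\label{eq:Q}
 Q(\xi)\coloneqq\limsup_{\e\to0}\frac{\log\Med\bigl(\e^{-1}L_\e((0,0),(1,1))\bigr)}{\xi\log(1/\e)},
 \qquad \xi_c\coloneqq\sup\{\xi>0:Q(\xi)>2\},
\end{equation}
where $\Med$ denotes the smallest median. Since $\ell^\xi$ norms are non-increasing in $\xi$, so is $Q$. The threshold $2$ appears because the maximum of $h_\e$ on the unit square is about $2\log(1/\e)$. Thus $Q(\xi)>2$ says that the passage time beats the largest single weight by a power of $\e$. As in the undirected theory, we call $\xi<\xi_c$ the \emph{subcritical phase}.

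\subsection{Main results}

\begin{maintheorem}[Scaling limit]\label{thm:limit}
Let $\xi<\xi_c$. There is a random continuous function $D_h$ on $\{(u,v):u\preceq v\}$ with the following property. For every rule and every mollifier there are deterministic numbers $a_\e$ and a constant $C$ such that
\[
 C^{-1}\e^{1-\xi Q(\xi)}\le a_\e\le C\e^{1-\xi Q(\xi)}
\]
and, as $\e\to0$,
\[
 a_\e^{-1}L_\e\longrightarrow D_h\qquad\text{in probability, uniformly on compact sets.}
\]
\end{maintheorem}

The next result shows that the subcritical phase is a substantial interval.

\begin{maintheorem}[Extent of the subcritical phase]\label{thm:phase}
We have $1\le\xi_c\le2$. Moreover, $Q(\xi)\ge\xi+1/\xi$ for all $\xi\in(0,1)$.
\end{maintheorem}

The expected weight of a fixed diagonal segment is of order $\e^{-\xi^2/2}$. For $\xi<1$, Theorems \ref{thm:limit} and \ref{thm:phase} give $a_\e\ge C^{-1}\e^{-\xi^2}$, so optimizing over paths at least doubles the exponent.

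The limit satisfies the directed versions of the axioms for the LQG metric in \cite{GM21}. Below, $\Rect(u,v)$ is the closed rectangle with corners $u\preceq v$.

\begin{maintheorem}[Properties of the limit]\label{thm:axioms}
Let $\xi<\xi_c$ and $Q=Q(\xi)$.
\begin{enumerate}[label=(\roman*)]
\item \emph{(Directed metric).} Almost surely, $D_h(u,v)+D_h(v,w)\le D_h(u,w)$ for all $u\preceq v\preceq w$, and $D_h(u,v)>0$ if and only if $u\prec v$.
\item \emph{(Locality).} For each open set $U$, the values $D_h(u,v)$ with $\Rect(u,v)\subset U$ are almost surely determined by the restriction of $h$ to $U$.
\item \emph{(Weyl scaling).} Let $f$ be a random continuous function, coupled with $h$ in any way. The convergence in Theorem \ref{thm:limit} holds with $h+f$ in place of $h$, with the same $a_\e$, and the limit is
\begin{equation}\label{eq:weyl}
 D_{h+f}(u,v)=\sup_{N\ge1}\ \sup_{u=z_0\preceq\cdots\preceq z_N=v}\ \sum_{i=1}^N\Bigl(\min_{\Rect(z_{i-1},z_i)}e^{\xi f}\Bigr)D_h(z_{i-1},z_i).
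\end{equation}
\item \emph{(Coordinate change).} For fixed $r>0$ and $z\in\R^2$, almost surely
\[
 D_h(ru+z,rv+z)=D_{h(r\cdot+z)+Q\log r}(u,v)\qquad\text{for all }u\preceq v.
\]
\end{enumerate}
\end{maintheorem}

A \emph{geodesic} of $D_h$ is a directed path along which the reverse triangle inequality in (i) is an equality.

\begin{maintheorem}[Geodesics]\label{thm:geo}
Let $\xi<\xi_c$.
\begin{enumerate}[label=(\roman*)]
\item Almost surely, every pair $u\preceq v$ is joined by a geodesic. For fixed $u\preceq v$ the geodesic is almost surely unique, and the maximizers for $L_\e(u,v)$ converge to it uniformly, in probability.
\item Almost surely, every geodesic $\pi$ satisfies $\pi'(s)\in\{(1,0),(0,1)\}$ for almost every $s$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
Undirected LQG geodesics have Euclidean dimension greater than one \cite{FG24}, whereas directedness forces a path to be Lipschitz, a contrast pointed out in \cite{GGN24}. Theorem \ref{thm:geo}(ii) shows how roughness survives this constraint. A geodesic is tangent to the axes almost everywhere, yet horizontal and vertical segments have zero $D_h$-length. So a geodesic between points $u\prec v$ is a singular staircase with infinitely many steps.
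\end{remark}

\begin{remark}
We do not determine $Q(\xi)$ or $\xi_c$. By analogy with \cite{DG19} one expects $\xi Q(\xi)-1$ to be of order $\xi^{4/3}$ for small $\xi$. For $\xi>\xi_c$ one expects a discontinuous limit dominated by extreme weights, as in \cite{HM07}. Neither statement is proved here. We also do not prove that the properties in Theorem \ref{thm:axioms} characterize $D_h$.
\end{remark}

\subsection*{Organization}
Section \ref{sec:ideas} describes the strategy, and Section \ref{sec:prelim} sets up the white noise decomposition and some elementary estimates. Section \ref{sec:multi} proves the multi-scale inequality. Section \ref{sec:exponent} applies it to the growth exponent, and Section \ref{sec:compact} produces subsequential limits. Section \ref{sec:unique} shows that these limits coincide and proves Theorems \ref{thm:limit}--\ref{thm:axioms}. Theorem \ref{thm:geo} is proved in Section \ref{sec:geo}.

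\section{Proof ideas}\label{sec:ideas}

Split the field at scale $2^{-m}$ into a coarse part and an independent fine part. Call a sequence of squares of side $2^{-m}$ a \emph{strict chain} if each lies strictly above and to the right of the previous one. A single path can cross all of them from corner to corner. Choosing the best strict chain for the coarse field therefore bounds the mean passage time from below. This gives a supermultiplicative sequence and a growth exponent $\lambda$, which will turn out to equal $\xi Q-1$.

The difficulty is that an optimal path need not follow a strict chain. It may run along a row, visiting many squares without crossing any of them diagonally. Such a stretch also resists local modification, since there is no vertical room for a detour. Proposition \ref{prop:multi} deals with this by merging $K$ scales at a time. Inside a large square, a path may stay in one row or column of small squares. Its weight then grows at most at the one-dimensional rate
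\[
 \lambda_*\coloneqq\max\{\xi^2/2,\ 2\xi-1\}.
\]
The large squares where this does not happen split into a bounded number of strict chains. If $\lambda>\lambda_*$, the rows and the unusually heavy squares together leave a remainder of the same form as the original problem, on a coarser grid and smaller by a factor of four. Iteration bounds every path by strict chains at nearby scales.

For $\xi\ge1$, the inequality $\lambda>\lambda_*$ follows from subcriticality. For $\xi<1$ we obtain it from a weighted form of the Erd\H{o}s--Szekeres theorem \cite{ES35}: the product of the best up-right weight and the best down-right weight is at least the sum of all the squared weights. This gives $\lambda\ge\xi^2$.

Subsequential limits come from an Efron--Stein argument, in the spirit of \cite{DDDF20}. To compare two limits $D$ and $D'$, we follow the strategy of Gwynne and Miller \cite{GM21} (see also \cite{DG23}). We consider the best constant $c_*$ with $D'\ge c_*D$, and we use bump functions to steer the geodesic through places where $D'$ does better than this. The local modification also resembles that of van den Berg and Kesten \cite{BK93}. Two features make the argument short in our setting. Proposition \ref{prop:multi} provides room for detours at every small scale. Also, because we normalize by means, the favorable configuration can be taken to be an ordinary dyadic square.

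\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
Positive constants $c,C$ may change from line to line. They may depend on $\xi$, the rule and the mollifier, and further dependence is shown by subscripts. We write $\|\cdot\|_q$ for the $L^q(\P)$ norm and $x_+=\max\{x,0\}$. When $\xi<2$ we put
\[
 p\coloneqq2/\xi>1.
\]

\subsection{Plane geometry}
The lower left and upper right corners of a rectangle $R$ are denoted by $R^-$ and $R^+$, and we abbreviate $L(R)=L(R^-,R^+)$. Let $\sS=[0,1]^2$. For an integer $m\ge0$, let $\BB_m$ be the set of closed dyadic squares of side $2^{-m}$. A rectangle is \emph{dyadic} if it is a finite union of squares from some $\BB_m$. For a square $B$, we write $aB$ for the concentric square whose side is $a$ times as long.

A \emph{chain} in $\BB_m$ is a sequence of distinct squares whose row and column indices are both non-decreasing. It is \emph{strict} if both indices are increasing. The ancestors in $\BB_j$, $j\le m$, of the squares of a chain form a chain.

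\begin{lemma}\label{lem:geom}
Let $L$ be the last passage time for any rule and any continuous field.
\begin{enumerate}[label=(\roman*)]
\item $L$ satisfies the reverse triangle inequality. In particular $L(R)$ is increasing in $R$, and $L(R)\ge\sum_{B\in\cC}L(B)$ for every strict chain $\cC$ inside $R$. The weight that any directed path collects in the interior of $R$ is at most $L(R)$.
\item If $R$ is a union of squares of $\BB_m$, every directed path in $R$ can be cut into consecutive pieces lying in the squares of a chain inside $R$. Hence $L(R)\le\max_\cC\sum_{B\in\cC}L(B)$.
\item Let $U$ be a square, and let $\omega$ be the supremum of $L(R)$ over rectangles $R\subset U$ with a side of length at most $\delta$. If the corners of $R,R'\subset U$ differ by at most $\delta$ in each coordinate, then $|L(R)-L(R')|\le5\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because weights are additive and non-negative. For (ii), cut the path at the grid lines. For (iii), let $R''$ be the smallest rectangle containing $R$ and $R'$. Cutting a path in $R''$ at the four lines bounding $R$ gives at most five pieces. Each lies in $R$ or in a rectangle with a side at most $\delta$. So $0\le L(R'')-L(R)\le5\omega$, and the same holds for $R'$.
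\end{proof}

\subsection{White noise decomposition}
Fix a smooth radial function $\sk\ge0$ with compact support in the open unit disc, such that $\sk(0)>0$ and $\int\sk^2=1$. Let $W$ be white noise on $\R^2\times(0,\infty)$ with intensity $r^{-3}\,dy\,dr$. For $0\le j\le m\le\infty$ put
\[
 \phi_{j,m}(z)\coloneqq\int_{\R^2\times[2^{-m},2^{-j})}\sk\Bigl(\frac{z-y}{r}\Bigr)W(dy,dr),\qquad \phi_m\coloneqq\phi_{0,m},\qquad\phi\coloneqq\phi_{0,\infty}.
\]
For finite $m$ these are smooth stationary fields of variance $(m-j)\log2$, and $\phi$ is a random distribution. The covariance of $\phi_{j,m}$ is $\int_{2^{-m}}^{2^{-j}}(\sk*\sk)((z-z')/r)\,dr/r$. Integrating over all $r>0$ instead gives the kernel $-\log|z-z'|$ on test functions of mean zero. The scales $r\ge1$ contribute a smooth function, modulo constants. We may therefore realize the GFF as
\begin{equation}\label{eq:coupling}
 h=\phi+f_0,\qquad f_0\text{ a random continuous function.}
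\end{equation}
We work with $\phi$ until Section \ref{sec:unique}. Let $\cF_m$ be generated by $W$ on $\R^2\times[2^{-m},1)$.

\begin{definition}[Local families]
A family $X=(X_B)_{B\in\BB_m}$ of non-negative random variables is \emph{local} if each $X_B$ is determined by $W$ on $13B\times(0,2^{-m})$. We write $\|X\|\coloneqq\sup_B\|X_B\|_p$.
\end{definition}

A local family is independent of $\cF_m$, and it splits into $169$ classes of mutually independent variables. For $B\in\BB_m$ and $j\le m$ define
\[
 \op_j(B)\coloneqq\max_{11B}\phi_{j,m},\qquad \up_j(B)\coloneqq\min_{11B}\phi_{j,m},\qquad g(B)\coloneqq2^{-m}\max_{11B}|\nabla\phi_m|,
\]
and write $\op=\op_0$ and $\up=\up_0$. If $B\subset A\in\BB_j$, then
\begin{equation}\label{eq:split}
 \op(B)\le\op(A)+\op_j(B),\qquad \up(B)\ge\up(A)+\up_j(B),\qquad \op(B)-\up(B)\le16g(B).
\end{equation}
For $A\in\BB_j$ put $g^\circ(A)\coloneqq2^{-j}\max_{11A}|\nabla\phi_{j,j+1}|$. These variables form a local family. Their law does not depend on $A$ or $j$, and it has a Gaussian tail. If $B^{(i)}\in\BB_{m-i}$ denotes the ancestor of $B\in\BB_m$, then
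\begin{equation}\label{eq:grad}
 g(B)\le\sum_{i=1}^m2^{-i}g^\circ(B^{(i)}).
\end{equation}

For $z\in B$, the variable $\op_j(B)$ is at most the sum of the independent terms $\phi_{m-i,m-i+1}(z)+16\cdot2^{-i}g^\circ(B^{(i)})$, $1\le i\le m-j$. For $s>0$, the $i$th term has exponential moment of order $s$ at most $2^{s^2/2}(1+C_s2^{-i})$. Hence
\begin{equation}\label{eq:expmom}
 \E e^{s\op_j(B)}\le C_s2^{(m-j)s^2/2}.
\end{equation}
In particular, for $q>0$,
\begin{equation}\label{eq:lq}
 \Bigl(\sum_{B\in\BB_m,\,B\subset\sS}\E\bigl(2^{-m}e^{\xi\op(B)}\bigr)^q\Bigr)^{1/q}\le C_q2^{\zeta(q)m},\qquad \zeta(q)\coloneqq\frac2q+\frac{q\xi^2}2-1 .
\end{equation}
Note that $\zeta(2/\xi)=2\xi-1$.

Write $\e=2^{-t}$, where $t\ge0$ is an integer under rule (L) and is real otherwise. Let $\cL_t$ be the last passage time with $\phi$ in place of $h$. For $m\le t$, let $\cL_t^{(m)}$ be the one with $\phi_{m,\infty}$ in place of $h$. By scaling, for $z\in2^{-m}\Z^2$,
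\begin{equation}\label{eq:scaling}
 \bigl(2^m\cL^{(m)}_t(z+2^{-m}R)\bigr)_R\ \text{ has the same law as }\ \bigl(\cL_{t-m}(R)\bigr)_R .
\end{equation}
The value of $\phi_{m,\infty}*\chi_\e$ at a point involves only noise at spatial distance less than $2\cdot2^{-m}$ from it. So passage times $\cL^{(m)}_t(R)$ with $R\subset9B$ give local families. On $9B$, the function $\phi_m*\chi_\e$ is an average of values of $\phi_m$ on $11B$. Therefore
\begin{equation}\label{eq:sandwich}
 e^{\xi\up(B)}\cL_t^{(m)}(R)\le\cL_t(R)\le e^{\xi\op(B)}\cL_t^{(m)}(R)\qquad\text{for }B\in\BB_m,\ R\subset9B .
\end{equation}
Finally, let
\[
 a(t)\coloneqq\E\cL_t(\sS).
\]
For $t$ in a bounded set, $\phi*\chi_\e$ is a smooth Gaussian field with uniform bounds on its covariance. So on such a set $a(t)$ is bounded away from zero and every moment of $\cL_t(\sS)$ is bounded.

\subsection{A maximal inequality}
The following lemma uses a standard truncation going back to Hoffmann-J\o{}rgensen \cite{HJ74}. We will apply it conditionally on $\cF_m$, with $\cF_m$-measurable coefficients.

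\begin{lemma}\label{lem:max}
Let $\Pi$ be a finite set. For each $\tau\in\Pi$, let $(X_{B,\tau})_B$ be a local family indexed by a fixed finite subset of $\BB_m$. Put
\[
 \mu\coloneqq\max_\tau\sum_B\E X_{B,\tau},\qquad \Delta^p\coloneqq\sum_B\E\max_\tau X_{B,\tau}^p .
\]
Then
\[
 \Bigl\|\Bigl(\max_\tau\sum_BX_{B,\tau}-2\mu\Bigr)_+\Bigr\|_p\le C\Delta\log(2|\Pi|).
\]
\end{lemma}

\begin{proof}
We may assume $\Delta=1$. It suffices to bound the positive part of $\max_\tau\sum_B(X_{B,\tau}-2\E X_{B,\tau})$ with $B$ restricted to one of the $169$ independent classes. Since $e^x\le1+2x$ on $[0,1]$, we have
\[
 \E\exp\sum_B\bigl(\min\{X_{B,\tau},1\}-2\E X_{B,\tau}\bigr)\le1.
\]
So the maximum over $\tau$ of the truncated sums exceeds $x$ with probability at most $|\Pi|e^{-x}$, and its positive part has norm at most $C\log(2|\Pi|)$.

The part removed by the truncation is at most $\sum_BY_B\1_{Y_B>1}$, where $Y_B=\max_\tau X_{B,\tau}$. The number $N$ of squares with $Y_B>1$ is a sum of independent indicators with $\E N\le1$, so $\E e^N\le e^2$. By H\"older's inequality and independence,
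\[
 \E\Bigl(\sum_BY_B\1_{Y_B>1}\Bigr)^p\le\sum_B\E\bigl[N^{p-1}Y_B^p\1_{Y_B>1}\bigr]\le\E(1+N)^{p-1}\sum_B\E Y_B^p\le C.\qedhere
\]
\end{proof}

\section{A multi-scale bound for directed paths}\label{sec:multi}

In this section $\xi<2$. Fix $\beta>\lambda_*$, $C_0\ge1$, and positive numbers $(\rho_m)_{m\ge0}$ such that
\begin{equation}\label{eq:decay}
 \rho_{m+i}\le C_02^{-(1+\beta)i}\rho_m\qquad\text{for all }m,i\ge0 .
\end{equation}
Constants may depend on $\beta$ and $C_0$. Fix also a dyadic rectangle $R$ and a bounded random variable $F\ge0$. Unless stated otherwise, chains in this section consist of squares that meet the interior of $R$. For $B\in\BB_m$ put $w_B\coloneqq\rho_me^{\xi\op(B)}$. For a local family $X$ and $H>0$ define
\[
 \Psi_m(X)\coloneqq\max_\cC\sum_{B\in\cC}w_BX_B,\qquad
 Z_m(H)\coloneqq\max_\cC\sum_{B\in\cC}w_B\1_{g(B)>H},\qquad
 Y_m\coloneqq\max_{\cC\text{ strict}}\sum_{B\in\cC}\rho_me^{\xi\up(B)},
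\]
where the maxima are over chains in $\BB_m$. Finally let
\[
 N_m\coloneqq\sup_{\|X\|\le1}\E[F\,\Psi_m(X)],\qquad y_m\coloneqq\E[F\,Y_m].
\]
Each $N_m$ is finite by \eqref{eq:expmom}.

\begin{proposition}[Chains are dominated by strict chains]\label{prop:multi}
There are $\theta\in(0,1)$ and $C_1<\infty$, depending only on $\xi,\beta,C_0$, and a finite $C'$, which may also depend on $R$, $F$ and $\rho_0$, such that for all $m\ge0$,
\begin{equation}\label{eq:multi}
 N_m\le C_1\sum_{i=0}^m\theta^iy_{m-i}+C'\theta^m .
\end{equation}
Moreover, with $\gamma_i(H)\coloneqq C^ie^{-cH^2i^2}$ for constants $c,C$ depending only on $\xi$ and $C_0$,
\begin{equation}\label{eq:steep}
 \E[F\,Z_m(H)]\le\sum_{i=1}^m\gamma_i(H)N_{m-i}.
\end{equation}
\end{proposition}

We first bound the weight near straight lines, simultaneously for all lines. Uniform estimates of this kind for random measures go back to \cite{SS18,FJ19}. The \emph{tube} of a line $\Lambda$ in $\BB_m$ is the set of squares $B\in\BB_m$ with $B\subset\sS$ and $3B\cap\Lambda\ne\emptyset$. A tube is determined by the positions of $O(4^m)$ grid points relative to $\Lambda$, so there are at most $2^{C(m+1)}$ tubes. Every row and every column of $\sS$ lies in a tube.

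\begin{lemma}[Tubes]\label{lem:tube}
Uniformly over local families $X$ on $\BB_m$, as $m\to\infty$,
\[
 \Bigl\|\max_{\sT}\sum_{B\in\sT}2^{-m}e^{\xi\op(B)}X_B\Bigr\|_p\le2^{(\lambda_*+o(1))m}\|X\|,
\]
where the maximum is over tubes in $\BB_m$.
\end{lemma}

\begin{proof}
Let $U_m$ be the maximum for $X\equiv1$. By Lemma \ref{lem:max} given $\cF_m$, and by \eqref{eq:lq}, the left side is at most $(2\|U_m\|_p+C(m+1)2^{(2\xi-1)m})\|X\|$. So it suffices to bound $U_m$.

Fix $K\ge1$ and let $j=m-K\ge0$. By \eqref{eq:split},
\[
 U_m\le\max_\sT\sum_{A\in\BB_j,\,A\subset\sS}2^{-j}e^{\xi\op(A)}V_{A,\sT},\qquad V_{A,\sT}\coloneqq\sum_{B\in\sT,\,B\subset A}2^{-K}e^{\xi\op_j(B)} .
\]
The families $V_{\cdot,\sT}$ are local, and $V_{A,\sT}=0$ unless $A$ is in the tube in $\BB_j$ of the same line. The sum defining $V_{A,\sT}$ has at most $C2^K$ terms. So \eqref{eq:expmom} gives $\E V_{A,\sT}\le C2^{K\xi^2/2}$ and $\|\max_\sT V_{A,\sT}\|_p\le C_K$. Lemma \ref{lem:max} given $\cF_j$, together with \eqref{eq:lq}, yields
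\[
 \|U_m\|_p\le C2^{K\xi^2/2}\|U_{m-K}\|_p+C_K\,m\,2^{(2\xi-1)m},
\]
where $C$ does not depend on $K$. Thus $\limsup_m m^{-1}\log_2\|U_m\|_p\le\max\{\xi^2/2+C/K,\,2\xi-1\}$. Now let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:multi}]
\emph{Step 1: squares with a large gradient.}
Since $\sum_{i\ge1}i2^{-i}=2$, the bound \eqref{eq:grad} shows that $g(B)>H$ forces $g^\circ(B^{(i)})>Hi/2$ for some $i\in\{1,\dots,m\}$. Hence, by \eqref{eq:split} and \eqref{eq:decay}, $Z_m(H)\le\sum_{i=1}^m\Psi_{m-i}(X^i)$, where for $A\in\BB_{m-i}$,
\[
 X^i_A\coloneqq C_0\1_{g^\circ(A)>Hi/2}\sum_{B\in\BB_m,\,B\subset A}e^{\xi\op_{m-i}(B)}.
\]
This family is local. The Cauchy--Schwarz inequality and \eqref{eq:expmom} give $\|X^i\|\le C^ie^{-cH^2i^2}$. This proves \eqref{eq:steep}.

\smallskip
\emph{Step 2: passing to a coarser grid.}
Let $X$ be local on $\BB_m$ with $\|X\|\le1$, and let $j=m-K\ge0$, with $K$ to be chosen. For $B\in\BB_m$ inside $A\in\BB_j$ we have $w_B\le w_Av_B$, where $v_B\coloneqq C_02^{-(1+\beta)K}e^{\xi\op_j(B)}$. Put
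\[
 V_A\coloneqq\sum_{B\subset A}v_B,\qquad \Sigma_A\coloneqq\sum_{B\subset A}v_BX_B,\qquad
 \Sigma_A'\coloneqq\max_{\substack{\text{rows and}\\ \text{columns of }A}}\ \sum_{B\text{ in it}}v_BX_B .
\]
After rescaling $A$ to $\sS$, Lemma \ref{lem:tube} gives $\|\Sigma_A'\|_p\le C_02^{-(\beta-\lambda_*-o(1))K}$. Lemma \ref{lem:max} given $\cF_m$, applied to a single sum, and \eqref{eq:lq} give $\|(\Sigma_A-2V_A)_+\|_p\le C2^{-(\beta-\lambda_*)K}$. Fix $K$ so that both bounds are at most $1/12$. The law of $V_A$ depends only on $K$, so we can then fix $M$ with $\|(2V_A-M)_+\|_p\le1/12$. The family
\[
 X'_A\coloneqq\Sigma'_A+(\Sigma_A-M)_+,\qquad A\in\BB_j,
\]
is local and satisfies $\|X'\|\le1/4$.

Consider a chain $\cC$ in $\BB_m$. Call one of its ancestors $A\in\BB_j$ \emph{wide} if the squares of $\cC$ inside $A$ lie neither in a single row nor in a single column. If $A$ is not wide, those squares contribute at most $w_A\Sigma_A'$ to $\sum_\cC w_BX_B$. If $A$ is wide, they contribute at most $w_A(M+(\Sigma_A-M)_+)$.

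Inside a wide square, both indices of $\cC$ increase. A row or column of $\BB_j$ therefore contains fewer than $2^K$ wide squares. Listing the wide squares in order and taking every $2^K$-th one splits them into at most $2^K$ strict chains. By \eqref{eq:split}, the sum of $w_A$ over a strict chain is at most $e^{16\xi H}Y_j+Z_j(H)$. Hence, for every $H>0$,
\[
 \Psi_m(X)\le\Psi_j(X')+M2^K\bigl(e^{16\xi H}Y_j+Z_j(H)\bigr).
\]

\smallskip
\emph{Step 3: iteration.}
Multiplying by $F$, taking expectations and using \eqref{eq:steep}, we get for $m\ge K$,
\begin{equation}\label{eq:rec}
 N_m\le\tfrac14N_{m-K}+M2^K\sum_{i=1}^{m-K}\gamma_i(H)N_{m-K-i}+M2^Ke^{16\xi H}y_{m-K}.
\end{equation}
Let $\theta=2^{-1/K}$. Fix $H$ so large that $M2^K\sum_{i\ge1}\gamma_i(H)\theta^{-K-i}\le1/4$, and put $C_1=8M2^Ke^{16\xi H}$. Write $\Gamma_m$ for the right side of \eqref{eq:multi}, with $C'$ large enough that $N_m\le\Gamma_m$ for $m<K$. We have $\Gamma_{m-i}\le\theta^{-i}\Gamma_m$ and $y_{m-K}\le2\Gamma_m/C_1$. If \eqref{eq:multi} holds below $m$, the three terms of \eqref{eq:rec} are thus at most $\frac12\Gamma_m$, $\frac14\Gamma_m$ and $\frac14\Gamma_m$. This completes the induction.
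\end{proof}

\section{The growth exponent}\label{sec:exponent}

Let
\[
 b_m\coloneqq\E\max_{\cC}\sum_{B\in\cC}2^{-m}e^{\xi\up(B)},
\]
where the maximum is over strict chains of $\BB_m$ inside $\sS$. Choose the best strict chain at one scale, and then the best strict chain for the finer field within each of its squares. The result is a strict chain, so \eqref{eq:split} and independence give $b_{j+m}\ge b_jb_m$. By Fekete's lemma and \eqref{eq:expmom},
\begin{equation}\label{eq:lambda}
 \lambda\coloneqq\lim_{m\to\infty}\frac{\log_2b_m}m=\sup_{m\ge1}\frac{\log_2b_m}{m}<\infty .
\end{equation}
This number does not depend on the rule or the mollifier. Lemma \ref{lem:geom}, \eqref{eq:scaling} and \eqref{eq:sandwich} give, for $m\le t$,
\begin{equation}\label{eq:twosided}
 a(t)\ge b_m\,a(t-m),\qquad \cL_t(\sS)\le\max_{\cC}\sum_{B\in\cC}e^{\xi\op(B)}\cL_t^{(m)}(B),
\end{equation}
where the last maximum is over all chains of $\BB_m$ inside $\sS$.

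\begin{proposition}\label{prop:exponent}
If $\xi\ge2$, then $Q(\xi)\le2$. If $\xi<1$, then $\lambda\ge\xi^2$. Moreover, if $\xi<1$ or $\xi<\xi_c$, then
\begin{equation}\label{eq:standing}
 \xi<2\qquad\text{and}\qquad\lambda>\lambda_* .
\end{equation}
\end{proposition}

We need the weighted Erd\H{o}s--Szekeres inequality. It is known (see for instance \cite{TWY16}), and the proof below is a version of Seidenberg's labelling argument \cite{Sei59}.

\begin{lemma}\label{lem:ES}
Attach a number $x_B\ge0$ to each square $B\in\BB_m$ inside $\sS$. Let $I$ be the largest sum of these numbers along a chain. Let $I'$ be the same quantity after reflecting the array top to bottom. Then $II'\ge\sum_Bx_B^2$.
\end{lemma}

\begin{proof}
Let $I_B$ and $I_B'$ be the largest sums along a chain, respectively a reflected chain, that ends at $B$. If $B$ precedes $A$ in some chain, then $I_A-x_A\ge I_B$, and likewise for reflected chains. Any two squares lie on a common chain or on a common reflected chain. So the open squares $(I_B-x_B,I_B)\times(I_B'-x_B,I_B')$ are disjoint. They all lie in $[0,I]\times[0,I']$, and comparing areas gives the claim.
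\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exponent}]
Take $m=\lfloor t\rfloor$. Then the local family $X_B=2^m\cL_t^{(m)}(B)$ has all moments bounded uniformly in $t$. If $\xi\ge2$, the function $x^{2/\xi}$ is subadditive, so \eqref{eq:twosided} and \eqref{eq:lq} give $\E\cL_t(\sS)^{2/\xi}\le C2^{(2\xi-1)2t/\xi}$. By \eqref{eq:coupling}, the variables $\e^{2\xi-1}L_\e(\sS)$ are tight. Hence $Q(\xi)\le2$.

Now let $\xi<2$ and $\beta>\max\{\lambda,\lambda_*\}$. Apply Proposition \ref{prop:multi} with $\rho_m=2^{-(1+\beta)m}$, $R=\sS$ and $F=1$. Then $y_m=2^{-\beta m}b_m\le1$, so $N_m$ is bounded. That is, for every local family $X$,
\begin{equation}\label{eq:allchains}
 \E\max_\cC\sum_{B\in\cC}2^{-m}e^{\xi\op(B)}X_B\le C_\beta2^{\beta m}\|X\| .
\end{equation}
With \eqref{eq:twosided} this gives $a(t)\le C_\beta2^{\beta t}$. Using \eqref{eq:coupling} again, we conclude that
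\begin{equation}\label{eq:Qupper}
 \xi Q(\xi)-1\le\max\{\lambda,\lambda_*\}.
\end{equation}

Suppose $\xi<1$, and apply Lemma \ref{lem:ES} to $x_B=2^{-m}e^{\xi\op(B)}$. By symmetry $I$ and $I'$ have the same law, so
\[
 \E I\ge\E\sqrt{II'}\ge\E\Bigl(\int_\sS e^{2\xi\phi_m}\,dz\Bigr)^{1/2}=2^{\xi^2m}\,\E\sqrt{\mathsf M_m},\qquad \mathsf M_m\coloneqq\int_\sS e^{2\xi\phi_m-2\xi^2\operatorname{Var}\phi_m}\,dz .
\]
Here $\mathsf M_m$ is the Gaussian multiplicative chaos martingale with parameter $2\xi<2$. By Kahane's theorem \cite{Kah85} it converges almost surely to a limit of mean one, so $\liminf_m\E\sqrt{\mathsf M_m}>0$. Comparing with \eqref{eq:allchains} for $X\equiv1$ gives $\xi^2\le\max\{\lambda,\lambda_*\}$. Since $\xi^2>\lambda_*$ when $\xi<1$, we get $\lambda\ge\xi^2>\lambda_*$.

Finally, if $1\le\xi<\xi_c$, then $Q(\xi)>2$. So $\xi<2$ and $\lambda_*=2\xi-1<\xi Q(\xi)-1$. Now \eqref{eq:Qupper} gives $\lambda>\lambda_*$.
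\end{proof}

\section{Concentration and compactness}\label{sec:compact}

For the rest of the paper we assume \eqref{eq:standing}. Fix $\beta\in(\lambda_*,\lambda)$, and then $q>p$ with $\zeta(q)<\beta$. For $m\le t$ define
\[
 D_t\coloneqq\frac{\cL_t}{a(t)},\qquad D_t^{(m)}\coloneqq\frac{2^m\cL_t^{(m)}}{a(t-m)},\qquad \rho_{m,t}\coloneqq\frac{2^{-m}a(t-m)}{a(t)} .
\]
Thus $D_t^{(m)}$ is a spatially rescaled copy of $D_{t-m}$, and $\E D_t^{(m)}(B)=1$ for $B\in\BB_m$. The bound \eqref{eq:sandwich} becomes
\begin{equation}\label{eq:sandwich2}
 \rho_{m,t}e^{\xi\up(B)}D_t^{(m)}(R)\le D_t(R)\le\rho_{m,t}e^{\xi\op(B)}D_t^{(m)}(R)\qquad\text{for }B\in\BB_m,\ R\subset9B .
\end{equation}
By \eqref{eq:lambda}, $b_i\ge C_0^{-1}2^{\beta i}$ for some $C_0$. The second part of \eqref{eq:twosided} with $m=1$ gives $a(t)\le Ca(t-1)$. Together with the first part, these show that
\begin{equation}\label{eq:rho}
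 \rho_{0,t}=1,\qquad c^i\le\frac{\rho_{m+i,t}}{\rho_{m,t}}\le C_02^{-(1+\beta)i}\qquad\text{for }m+i\le t .
\end{equation}

\begin{proposition}\label{prop:compact}
The following hold for every rule and mollifier.
\begin{enumerate}[label=(\roman*)]
\item \emph{(Moments).} $\sup_t\|D_t(\sS)\|_q<\infty$.
\item \emph{(Thin regions).} For $m\le t$ we have $\|\max_\sT\sum_{B\in\sT}D_t(B)\|_p\le C2^{-cm}$, where the maximum is over tubes in $\BB_m$. Consequently, for each square $U$, the supremum of $D_t(R)$ over rectangles $R\subset U$ with a side at most $2^{-m}$ has $L^p$ norm at most $C_U2^{-cm}$.
\item \emph{(Positivity).} For each dyadic square $B$, $\lim_{\delta\to0}\limsup_{t\to\infty}\P(D_t(B)\le\delta)=0$.
\item \emph{(Compactness).} Every sequence of values of $t$ tending to infinity has a subsequence $(t_n)$ for which there is a random continuous function $D$ with $\E\sup_{R\subset U}|D_{t_n}(R)-D(R)|\to0$ for all squares $U$.
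\item \emph{(Growth).} $c2^{\lambda t}\le a(t)\le C2^{\lambda t}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $x_t=\|D_t(\sS)\|_q$, which is finite. Fix a dyadic rectangle $R$ and $m\le t$, and write $Z=D_t(R)$. Given $\cF_m$, this is a function of finitely many independent blocks, namely the restrictions of $W$ to $B\times(0,2^{-m})$ for $B\in\BB_m$ near $R$. Let $Z^B$ be the value after resampling the block of $B$.

Resampling changes the mollified field only in the interior of $5B$. So $(Z-Z^B)_+$ is at most the weight that a maximizer for $Z$ collects there. This weight is at most $D_t(5B)$, and the sum of these weights over $B$ is at most $25Z$. Hence
\[
 (Z-Z^B)_+\le D_t(5B),\qquad \sum_B(Z-Z^B)_+^2\le25Z\max_BD_t(5B).
\]
By \eqref{eq:sandwich2}, \eqref{eq:rho} and \eqref{eq:lq},
\[
 \Delta\coloneqq\Bigl(\sum_B\E D_t(5B)^q\Bigr)^{1/q}\le C_R2^{-(\beta-\zeta(q))m}x_{t-m}.
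\]

We use two standard inequalities for a function $Z$ of independent blocks. For $q\ge2$, \cite[Theorem 2]{BBLM05} implies $\E(Z-\E Z)_+^q\le C_q\E(\sum_B(Z-Z^B)_+^2)^{q/2}$. For $1\le q\le2$, the von Bahr--Esseen inequality \cite{BE65}, applied to the Doob martingale, gives $\E|Z-\E Z|^q\le C\sum_B\E(Z-Z^B)_+^q$. Applying the relevant one given $\cF_m$, we find
\begin{equation}\label{eq:ES}
 \bigl\|(Z-\E[Z\mid\cF_m])_+\bigr\|_q\le C\bigl(\sqrt{\|Z\|_q\Delta}+\Delta\bigr).
\end{equation}

Next, $\E[Z\mid\cF_m]=\Phi_t(\phi_m)$ for a deterministic functional $\Phi_t$ on continuous functions on the closed unit neighborhood of $R$. It satisfies
\begin{equation}\label{eq:Phi}
 \Phi_t(f)\le e^{\xi\|f-f'\|_\infty}\Phi_t(f').
\end{equation}
Since $\E\Phi_t(\phi_m)=\E Z\le C_R$, this implies $\Phi_t(0)\le C_{R,m}$, and so $\Phi_t(\phi_m)\le C_{R,m}e^{\xi\|\phi_m\|_\infty}$.

Take $R=\sS$ and fix a large $m$. The last bound and \eqref{eq:ES} give $x_t\le C_m+\frac12x_t+\frac14x_{t-m}$ for $t\ge m$. As $x_t$ is bounded for $t\le m$, it is bounded for all $t$.

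\smallskip
(ii) Combine \eqref{eq:sandwich2}, \eqref{eq:rho}, part (i), and Lemma \ref{lem:tube} for $X_B=D_t^{(m)}(B)$. For the second claim, a thin rectangle in $U$ is covered by boundedly many rows or columns of unit squares, so Lemma \ref{lem:geom}(ii) applies.

\smallskip
(iii) By (i) and the Paley--Zygmund inequality, $\P(D_t^{(m)}(B')\ge1/2)\ge c$ for $B'\in\BB_m$. For large $m$ the square $B$ contains many such $B'$ for which these events are independent. So one of them occurs with probability close to one, uniformly in $t\ge m$. In that case \eqref{eq:sandwich2} and \eqref{eq:rho} give $D_t(B)\ge\frac12c^m\min_{11B}e^{\xi\phi_m}$. The right side is positive and does not depend on $t$.

\smallskip
(iv) Fix a dyadic rectangle $R$. By (i) and \eqref{eq:ES}, $\|D_t(R)-\E[D_t(R)\mid\cF_m]\|_1\le C_R2^{-cm}$ uniformly in $t\ge m$. For fixed $m$, the functionals $\Phi_t$ are locally bounded and equicontinuous on a separable space, by \eqref{eq:Phi}. So they converge pointwise along a subsequence, and $\Phi_t(\phi_m)$ converges in $L^1$ along it by dominated convergence.

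A diagonal argument over $m$ and $R$ gives a subsequence along which $D_t(R)$ converges in $L^1$ for every dyadic $R$. By (ii) and Lemma \ref{lem:geom}(iii), the convergence is locally uniform in $R$ and the limit is continuous.

\smallskip
(v) Apply Proposition \ref{prop:multi} with $\lambda$ in place of $\beta$, and with $\rho_m=2^{-(1+\lambda)m}$, $R=\sS$ and $F=1$. Then $y_m=2^{-\lambda m}b_m\le1$, so $N_m$ is bounded. By \eqref{eq:twosided} and (i),
\[
 a(t)\le C_*N_m2^{\lambda m}a(t-m)\qquad\text{for }m\le t,
\]
with $C_*$ independent of $m$ and $t$. Taking $m=\lfloor t\rfloor$ gives the upper bound.

By \eqref{eq:twosided} we also have $a(t)\ge cb_{\lfloor t\rfloor}=2^{(\lambda-o(1))t}$. If $C_*N_m<1$ for some $m\ge1$, iterating the display would contradict this. So $N_m\ge1/C_*$ for all $m\ge1$. By \eqref{eq:multi}, there are then $i_0$ and $c>0$ such that $\max_{i\le i_0}y_{m-i}\ge c$ for all large $m$. Since $y_m\ge y_iy_{m-i}$, it follows that $\inf_my_m>0$. This gives the lower bound.
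\end{proof}

\section{Uniqueness of the limit}\label{sec:unique}

Let $D$ and $D'$ be two limits given by Proposition \ref{prop:compact}(iv), built from the same noise $W$ but possibly from different rules and mollifiers. Denote the corresponding sequences by $t_n$ and $t'_n$. In this section we abbreviate
\[
 D_n=D_{t_n},\qquad D_n^{(m)}=D_{t_n}^{(m)},\qquad \rho_{m,n}=\rho_{m,t_n},
\]
and we use primes for the second sequence. Passing to subsequences, we may assume that $\rho_{m,n}\to\rho_m$ and $\rho'_{m,n}\to\rho'_m$ for each $m$. By \eqref{eq:rho}, these limits are positive and satisfy \eqref{eq:decay}.

Let $c_*$ be the largest $c\ge0$ such that, almost surely, $D'(R)\ge cD(R)$ for all rectangles $R$. Since $\E D(\sS)=\E D'(\sS)=1$, we have $c_*\le1$.

\begin{proposition}\label{prop:compare}
We have $\limsup_{m\to\infty}\rho'_m/\rho_m\le c_*$.
\end{proposition}

We first deduce the main theorems from this proposition.

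\subsection{Proofs of Theorems \ref{thm:limit}, \ref{thm:phase} and \ref{thm:axioms}}
Let $c_*'$ be defined like $c_*$, with $D$ and $D'$ exchanged. Proposition \ref{prop:compare} gives $\limsup\rho'_m/\rho_m\le c_*$ and $\limsup\rho_m/\rho'_m\le c_*'$, so $c_*c_*'\ge1$. Both constants are at most one, so both equal one, and $D=D'$. Thus $D_t$ converges as $t\to\infty$, locally uniformly in probability, to a limit $D$ that does not depend on the rule or the mollifier.

Next we add a continuous function to the field. Work along a sequence on which $D_t\to D$ locally uniformly almost surely. For continuous $f$, let $D^f_t$ be the normalized passage time for $\phi+f$. Let $\Theta_N(d)$ denote the inner supremum in \eqref{eq:weyl}, with $N$ steps and with $d$ in place of $D_h$. Fix a square $U$. We have $f*\chi_\e\to f$ uniformly on $U$. Concatenating maximizers gives a lower bound on $D_t^f$, and cutting a path into $N$ pieces of equal duration gives an upper bound:
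\[
 e^{-o(1)}\Theta_N(D_t)\le D_t^f\le e^{o(1)+\delta_N}\Theta_N(D_t)\qquad\text{on }U .
\]
Here $o(1)$ refers to $t\to\infty$, and $\delta_N\to0$ by uniform continuity of $f$. For fixed $N$, $\Theta_N(D_t)\to\Theta_N(D)$ uniformly. Hence $D^f_t\to\sup_N\Theta_N(D)$ locally uniformly, for all continuous $f$ simultaneously. The limit is continuous by Lemma \ref{lem:geom}(iii) and Proposition \ref{prop:compact}(ii), since on $U$ the ratio $D_t^f/D_t$ is bounded.

Take $f=f_0$ from \eqref{eq:coupling}, and put $a_\e\coloneqq a(\log_2(1/\e))$. We obtain that $a_\e^{-1}L_\e$ converges locally uniformly in probability to a continuous function $D_h$. Repeating the last argument with $h$ as the base field proves Theorem \ref{thm:axioms}(iii).

The reverse triangle inequality passes to the limit. Proposition \ref{prop:compact}(iii) shows that $D_h$ is positive on all dyadic squares, and hence on all non-degenerate rectangles. Proposition \ref{prop:compact}(ii) shows that it vanishes on all degenerate ones. This proves Theorem \ref{thm:axioms}(i). Part (ii) holds because $L_\e(R)$ is determined by $h$ on the $\e$-neighborhood of $R$.

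Since $D_h(\sS)\in(0,\infty)$, Proposition \ref{prop:compact}(v) and \eqref{eq:Q} give
\[
 \xi Q(\xi)-1=\lambda .
\]
All of this holds under \eqref{eq:standing}, and so, by Proposition \ref{prop:exponent}, whenever $\xi<\xi_c$ or $\xi<1$. This proves Theorem \ref{thm:limit}. For $\xi<1$ it gives $Q(\xi)\ge\xi+1/\xi>2$, so $\xi_c\ge1$. Proposition \ref{prop:exponent} also gives $\xi_c\le2$, which proves Theorem \ref{thm:phase}.

Finally we prove Theorem \ref{thm:axioms}(iv), using rule (A). The field $\wt h=h(r\cdot+z)$ is a GFF plus a random constant. Writing $\wt L$ for its passage times, we have $L_\e(ru+z,rv+z)=r\wt L_{\e/r}(u,v)$. After normalization, both sides converge to limits that are positive for $u\prec v$. So $\kappa(r)\coloneqq\lim_{\e\to0}ra_{\e/r}/a_\e$ exists, and $D_h(ru+z,rv+z)=\kappa(r)D_{\wt h}(u,v)$. By the bounds on $a_\e$, the number $\kappa(r)^j=\kappa(r^j)$ is within a constant factor of $r^{j\xi Q}$ for all $j\ge1$. Hence $\kappa(r)=r^{\xi Q}$. \qed

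\subsection{Squares where a detour is affordable}
We turn to the proof of Proposition \ref{prop:compare}. Fix $k$, a rectangle $R$ that is a union of squares of $\BB_k$, and a bounded $\cF_k$-measurable $F\ge0$ such that
\[
 \cE\coloneqq\E[F\,D(R)]>0.
\]
We use the notation of Section \ref{sec:multi} with these $R$ and $F$, and with the limits $\rho_m$. Below, $m\ge k$ is fixed first. Then $n$ is taken large, in particular so large that $\frac12\rho_m\le\rho_{m,n}\le2\rho_m$.

For $B\in\BB_m$ inside $R$, let $\cG_B$ be generated by $W$ outside $5B\times(0,2^{-m})$. Let $D_n^B$ be defined like $D_n$, except that weight collected in the interior of $9B$ is not counted. Both $D_n^B$ and $w_B$ are $\cG_B$-measurable.

\begin{definition}[Accessible squares]\label{def:acc}
Given parameters $K,M,H$, the square $B$ is \emph{accessible} if
\begin{enumerate}[label=(\alph*)]
\item $g(B)\le H$;
\item $\E[D_n^{(m)}(9B)\mid\cG_B]\le M$;
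\item some $P\in\BB_{m+K}$ inside $B$ satisfies
\[
 D_n^B(R^-,P^-)+D_n^B(P^+,R^+)\ge D_n^B(R)-2Mw_B .
\]
\end{enumerate}
This event is $\cG_B$-measurable.
\end{definition}

\begin{lemma}\label{lem:acc}
There are $K,M,H$, not depending on $k$, $R$ or $F$, such that for all large $m$ and then all large $n$,
\[
 \E\Bigl[F\sum_{B\text{ accessible}}w_B\Bigr]\ge\frac{\cE}{4M}.
\]
\end{lemma}

\begin{proof}
For $m\ge k$ and any strict chain $\cC$ in $R$, Lemma \ref{lem:geom}(i) and \eqref{eq:sandwich2} give
\[
 \E[D_n(R)\mid\cF_m]\ge\sum_{B\in\cC}\rho_{m,n}e^{\xi\up(B)}.
\]
Maximize over $\cC$, multiply by $F$, and let $n\to\infty$. This gives $y_m\le\cE$ for $m\ge k$. By Proposition \ref{prop:multi}, the sequence $N_m$ is bounded and
\begin{equation}\label{eq:limsupN}
 \limsup_{m\to\infty}N_m\le C_2\cE,\qquad C_2\coloneqq C_1/(1-\theta).
\end{equation}

Let $\omega_B$ be the supremum of $D_n^{(m)}$ over rectangles in $B$ with a side at most $2\cdot2^{-m-K}$. Call $B$ \emph{heavy} if $D_n^{(m)}(9B)>M$ or if (b) fails. By Markov's inequality this has probability at most $C/M$. The family
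\[
 X_B\coloneqq\omega_B+D_n^{(m)}(B)\1_{B\text{ heavy}}
\]
is local. By Proposition \ref{prop:compact}(i), (ii) and H\"older's inequality, $\|X\|\le C2^{-cK}+CM^{-(1/p-1/q)}$. Fix $K$ and $M$ so that this is at most $1/(16C_2)$. Then fix $H$ so that $2MC_2\sum_{i\ge1}\gamma_i(H)\le1/8$.

Cut a maximizer for $D_n(R)$ into pieces as in Lemma \ref{lem:geom}(ii). Consider the piece in $B$, and let $u,v$ be its endpoints. If $B$ is heavy, or if $\Rect(u,v)$ has a side at most $2\cdot2^{-m-K}$, then the piece has weight at most $2w_BX_B$ by \eqref{eq:sandwich2}.

Otherwise (b) holds, $D_n(9B)\le2Mw_B$, and $\Rect(u,v)$ contains a square $P\in\BB_{m+K}$. Rerouting the piece through $P^-$ and $P^+$ leaves the path unchanged outside $B$. So the left side of (c) is at least $D_n(R)-D_n(9B)\ge D_n^B(R)-2Mw_B$, and (c) holds. Thus the piece has weight at most $2Mw_B$, and $B$ is accessible unless $g(B)>H$.

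Summing over the pieces,
\[
 D_n(R)\le2\Psi_m(X)+2MZ_m(H)+2M\sum_{B\text{ accessible}}w_B .
\]
Multiply by $F$ and take expectations. By \eqref{eq:steep} and \eqref{eq:limsupN}, the first two terms on the right contribute at most $\cE/4+o(1)$ as $m\to\infty$, uniformly in large $n$. The left side tends to $\cE$ as $n\to\infty$. The lemma follows.
\end{proof}

\subsection{Steering the maximizer}
Keep $K,M,H$ as in Lemma \ref{lem:acc}.

\begin{lemma}\label{lem:plant}
Let $c_1>c_*$. There are an integer $K'$ and a number $\delta>0$, not depending on $k$, $R$ or $m$, with the following property. Suppose that $m'\coloneqq m+K+K'$ satisfies $\rho'_{m'}>c_1\rho_{m'}$, and that $n$ is large. Then for each $B\in\BB_m$ inside $R$ there is an event $E_B$ such that
\[
 \P(E_B\mid\cG_B)\ge\delta\,\1_{B\text{ accessible}},
\]
and on $E_B$ every maximizer for $D_n(R)$ passes through two points $u\preceq v$ in the interior of $B$ with
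\begin{equation}\label{eq:gain}
 D_n'(u,v)\ge c_*D_n(u,v)+\delta w_B .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\eta\in(0,1)$ so that $c_2\coloneqq c_1e^{-\xi\eta}(1-\eta)>c_*$. Choose $K'\ge4$ so that $16H2^{-K'}\le\eta/2$. Condition on $\cG_B$, assume that $B$ is accessible, and let $P$ be the first square, in some fixed order, that satisfies (c).

Let $S\in\BB_{m'}$ be the square whose lower left corner is the center of $P$. Then $11S$ lies in the interior of $P$. Let $m''=m'+K''$, where $K''\ge4$ is chosen below. Let $T_1,T_2\in\BB_{m''}$ be determined by $(9T_1)^+=S^-$ and $(9T_2)^-=S^+$, and put
\[
 \widehat S\coloneqq\Rect\bigl((9T_1)^-,(9T_2)^+\bigr)\subset3S.
\]
So $9T_1$, $S$ and $9T_2$ are placed corner to corner along the diagonal of $\widehat S$.

\smallskip
\emph{Step 1: a favorable configuration.}
For a constant $M'$, consider the following conditions:
\begin{enumerate}[label=(\arabic*)]
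\item $|\phi_{m,m'}|\le\eta/4$ on $11S$;
\item $D_n'^{(m')}(S)\ge(1-\eta)D_n^{(m')}(S)+\eta/2$;
\item $D_n^{(m')}(\widehat S)\le D_n^{(m')}(S)+\eta/4$;
\item $D_n^{(m)}(T_i)\ge1/M'$ for $i=1,2$;
\item $D_n^{(m)}(9B)\le M'$.
\end{enumerate}
Conditions (1)--(4) are determined by $W$ on $5B\times(0,2^{-m})$, so our conditioning does not affect their law.

A centered Gaussian measure on a separable Banach space charges every ball around the origin. So (1) has probability at least some $p_1>0$, which by scaling does not depend on $m$. The variable $D_n'^{(m')}(S)-(1-\eta)D_n^{(m')}(S)$ has mean $\eta$ and bounded $L^p$ norm. So (2) has probability at least some $p_2>0$. These two events involve disjoint ranges of scales, and hence are independent.

By Lemma \ref{lem:geom}(iii) and Proposition \ref{prop:compact}(ii), we can fix $K''$ so that (3) fails with probability at most $p_1p_2/6$. By Proposition \ref{prop:compact}(iii), and by (b) and Markov's inequality, we can then fix $M'$ so that each of (4) and (5) fails with conditional probability at most $p_1p_2/6$. Thus (1)--(5) hold together with conditional probability at least $p_1p_2/2$.

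\smallskip
\emph{Step 2: adding two bumps.}
For a constant $J>0$, let $\psi$ be $J$ times the indicator of $(3T_1\cup3T_2)\times[2^{-m''-1},2^{-m''})$. Its squared norm with respect to $r^{-3}\,dy\,dr$ is $CJ^2$. Put $\wt W\coloneqq W-\psi\,r^{-3}\,dy\,dr$, and use tildes for quantities computed from $\wt W$.

Let $E_B$ be the event that $B$ is accessible and $\wt W$ satisfies (1)--(5). The function $\psi$ is supported in $5B\times(0,2^{-m})$. So the Cameron--Martin formula and the Cauchy--Schwarz inequality give
\[
 \P(E_B\mid\cG_B)\ge e^{-CJ^2}(p_1p_2/2)^2\qquad\text{when $B$ is accessible.}
\]
Passing from $\wt W$ to $W$ does not change $\phi_m$ or $\phi_{m'}$. For either mollifier and large $n$, it increases the mollified field by a non-negative function that vanishes outside $7T_1\cup7T_2$ and is at least $cJ$ on $T_1\cup T_2$. In particular, on $E_B$ conditions (1) and (2) also hold for $W$. Moreover, \eqref{eq:sandwich2}, (a), (4) and (5) give
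\[
 \wt D_n(9B)\le2M'w_B,\qquad D_n(9T_i)\ge e^{c\xi J}\,\frac{e^{-16\xi H}}{2M'}\,w_B\quad(i=1,2).
\]
Fix $J$ so large that the last expression exceeds $2(M+M')w_B$.

\smallsk\emph{Step 3: the maximizer visits both bumps.}
Assume that $E_B$ occurs. By (c), a path through $P^-$, $9T_1$, $9T_2$ and $P^+$ shows that
\[
 D_n(R)\ge D_n^B(R)-2Mw_B+D_n(9T_1)+D_n(9T_2).
\]
A path that misses the interior of $9T_2$ has weight at most $D_n^B(R)+\wt D_n(9B)+D_n(9T_1)$, which is strictly smaller. The same holds with $T_1$ and $T_2$ exchanged. So every maximizer meets both $9T_1$ and $9T_2$.

Let $u$ be its last point in $9T_1$, and let $v$ be its first point in $9T_2$. Then $S\subset\Rect(u,v)\subset\widehat S$, and between $u$ and $v$ the maximizer avoids the bumps. Put $w\coloneqq\rho_{m',n}e^{\xi\op(S)}$. By \eqref{eq:sandwich2} and (3),
\[
 D_n(u,v)\le\wt D_n(\widehat S)\le w\bigl(D_n^{(m')}(S)+\eta/4\bigr).
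\]
By (a), (1) and the choice of $K'$, we have $\op(S)-\up(S)\le\eta$. Also $\rho'_{m',n}\ge c_1\rho_{m',n}$ for large $n$. So \eqref{eq:sandwich2} and (2) give
\[
 D_n'(u,v)\ge D_n'(S)\ge c_1e^{-\xi\eta}\,w\,D_n'^{(m')}(S)\ge c_2w\bigl(D_n^{(m')}(S)+\eta/2\bigr).
\]
Hence $D_n'(u,v)\ge c_*D_n(u,v)+c_2\eta w/4$. Finally, $w\ge\frac12c^{K+K'}e^{-\xi(16H+1)}w_B$ by \eqref{eq:rho}, (a) and (1). This proves \eqref{eq:gain} for a suitable $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare}]
Suppose that for some $c_1>c_*$ we have $\rho'_j>c_1\rho_j$ for infinitely many $j$. Let $K'$ and $\delta$ be given by Lemma \ref{lem:plant}. For $k,R,F$ as above, choose $m$ large enough for Lemma \ref{lem:acc} and such that $m+K+K'$ is one of these $j$. Put
\[
 \delta_n\coloneqq\sup_{R'\subset R}\bigl(|D_n(R')-D(R')|+|D_n'(R')-D'(R')|\bigr).
\]
Then $\E\delta_n\to0$, and $D_n'\ge c_*D_n-\delta_n$ on all rectangles inside $R$.

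Take a maximizer for $D_n(R)$. For each $B$ such that $E_B$ occurs, cut it at the points $u,v$ of Lemma \ref{lem:plant}. The pieces between these pairs are disjoint, because they lie in the interiors of distinct squares. There are at most $C_{R,m}$ pieces in all. Apply \eqref{eq:gain} to the pieces from Lemma \ref{lem:plant}, and $D_n'\ge c_*D_n-\delta_n$ to the others. The reverse triangle inequality for $D_n'$ gives
\[
 D_n'(R)\ge c_*D_n(R)+\delta\sum_Bw_B\1_{E_B}-C_{R,m}\delta_n .
\]
Multiply by $F$ and take expectations, noting that $Fw_B$ is $\cG_B$-measurable. Using Lemmas \ref{lem:acc} and \ref{lem:plant} and letting $n\to\infty$, we obtain
\[
 \E[F\,D'(R)]\ge\Bigl(c_*+\frac{\delta^2}{4M}\Bigr)\E[F\,D(R)].
\]
This is trivially true when $\cE=0$. So it holds for all large $k$ and all bounded non-negative $\cF_k$-measurable $F$.

Both $D(R)$ and $D'(R)$ are measurable with respect to $\sigma(\bigcup_k\cF_k)$. By martingale convergence, $D'(R)\ge(c_*+\delta^2/(4M))D(R)$ almost surely. The constant does not depend on the dyadic rectangle $R$, so by continuity the inequality holds for all rectangles at once. This contradicts the definition of $c_*$.
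\end{proof}

\section{Geodesics}\label{sec:geo}

\begin{proof}[Proof of Theorem \ref{thm:geo}(i)]
Work along a sequence on which $a_\e^{-1}L_\e\to D_h$ locally uniformly almost surely. Directed paths are $1$-Lipschitz, so maximizers between given endpoints have subsequential uniform limits. Every such limit is a geodesic. This proves existence, and it shows that convergence follows from uniqueness.

Fix $u\preceq v$. For a geodesic $\pi$ from $u$ to $v$, let $\nu_\pi$ be the image under $\pi$ of the measure with distribution function $s\mapsto D_h(u,\pi(s))$. For $f\in C_c^\infty(\R^2)$ put $G(\tau)=D_{h+\tau f}(u,v)$. This function is convex, as a limit of convex functions. By \eqref{eq:weyl}, $G(\tau)\ge\int e^{\xi\tau f}\,d\nu_\pi$, with equality at $\tau=0$.

A convex function is differentiable outside a countable set. By Fubini's theorem, for almost every $\tau$ the function $G$ is almost surely differentiable at $\tau$. Modulo additive constants, the laws of $h$ and $h+\tau f$ are equivalent, so the same holds at $\tau=0$. Therefore $\xi\int f\,d\nu_\pi=G'(0)$ for every geodesic $\pi$. Using a countable dense set of functions $f$, we see that almost surely $\nu_\pi$ is the same for all geodesics from $u$ to $v$.

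This measure determines $\pi$. Indeed, $\pi$ passes through the support of $\nu_\pi$. On each maximal time interval during which it is off the support, its $D_h$-length is zero. By Theorem \ref{thm:axioms}(i), it is a horizontal or vertical segment on that interval.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geo}(ii)]
Fix a large dyadic rectangle $U$ and an integer $K\ge2$. For a geodesic $\pi$ in $U$, let $\mathcal{I}(\pi)$ be the set of interior times $s$ at which $\pi'(s)$ exists and both of its coordinates exceed $2^{1-K}$. It suffices to show that almost surely $\mathcal{I}(\pi)$ has Lebesgue measure zero for all such $\pi$.

Let $D^{(m)}=\lim_{t\to\infty}D_t^{(m)}$, which is a rescaled copy of $D$. Given $H$ and $K'$, let $\mathcal{A}_B$ be the event, for $B\in\BB_m$, that
\begin{equation}\label{eq:flat}
 \min_{\substack{P\in\BB_{m+K}\\P\subset3B}}D^{(m)}(P)\le2e^{16\xi H}\max_{\text{lines }\Lambda}\sum_{\substack{P'\in\BB_{m+K'},\ P'\subset3B\\3P'\cap\Lambda\ne\emptyset}}D^{(m)}(P').
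\end{equation}
Its probability $\alpha$ does not depend on $B$ or $m$. The left side is almost surely positive. By Proposition \ref{prop:compact}(ii), the right side tends to zero in probability as $K'\to\infty$. So $\alpha\to0$ as $K'\to\infty$ with $H$ fixed. Call $B$ \emph{bad} if $\mathcal{A}_B$ occurs or $g(B)>H$.

We claim that if $s\in\mathcal{I}(\pi)$, then for all large $m$ every $B\in\BB_m$ containing $\pi(s)$ is bad. The restriction of $\pi$ to $[s,s+2^{-m}]$ is a geodesic in $3B$. For large $m$, the rectangle spanned by its endpoints contains some $P\in\BB_{m+K}$, and the path stays within $2^{-m-K'}$ of the tangent line $\Lambda$. So $D_h(P)$ is at most the sum of $D_h(P')$ over the squares $P'$ appearing in \eqref{eq:flat}. For large $m$, the function $e^{\xi f_0}$ varies by less than a factor of two on $3B$. If $g(B)\le H$, then the limit of \eqref{eq:sandwich2} gives \eqref{eq:flat}. This proves the claim.

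A directed path spends time at most $2\cdot2^{-m}$ in each square of $\BB_m$. By the claim and Fatou's lemma, the measure of every $\mathcal{I}(\pi)$ is therefore at most
\[
 \Xi\coloneqq\liminf_{m\to\infty}\ 2^{1-m}\max_\cC\#\{B\in\cC:B\text{ is bad}\},
\]
where the maximum is over chains of $\BB_m$ meeting $U$. There are at most $e^{C_U2^m}$ such chains, each with at most $C_U2^m$ squares. For a local family $X$ and $\tau>0$, a union bound and H\"older's inequality over the $169$ classes thus give
\[
 \E\max_\cC\sum_{B\in\cC}X_B\le\frac{C_U2^m}{\tau}\Bigl(1+\sup_B\log\E e^{\tau X_B}\Bigr).
\]
We apply this to $\1_{\mathcal{A}_B}$ with $\tau=\log(1/\alpha)$, and to $g^\circ$ at each coarser scale with $\tau=1$. A square of $\BB_{m-i}$ contains at most $2^{i+1}$ squares of a chain in $\BB_m$, so \eqref{eq:grad} gives $\E\max_\cC\sum_{B\in\cC}g(B)\le C_U2^m$. By Fatou's lemma again,
\[
 \E\,\Xi\le C_U\Bigl(\frac1{\log(1/\alpha)}+\frac1H\Bigr).
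\]
Letting $K'\to\infty$ and then $H\to\infty$ completes the proof.
\end{proof}

\end{document}
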